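\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{paragr}[Theorem]{}

\def\CO{\mathcal{O}} \def\CF{\mathcal{F}} \def\Z{\mathbb{Z}}
\def\foc{\mathfrak{foc}} \def\hyp{\mathfrak{hyp}}
\def\End{\mathrm{End}} \def\Hom{\mathrm{Hom}} \def\Ext{\mathrm{Ext}}
\def\sEnd{\underline{\mathrm{End}}} \def\sHom{\underline{\mathrm{Hom}}}
\def\hExt{\widehat{\mathrm{Ext}}{}}
\def\stmod{\underline{\mathrm{mod}}} \def\thick{\mathrm{thick}}
\def\tr{\mathrm{tr}} \def\Tr{\mathrm{Tr}} \def\rk{\mathrm{rk}}
\def\Id{\mathrm{Id}}

\title{On stable equivalences and the cohomology of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

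\begin{document}
\maketitle

\begin{abstract}
We show that the mod $p$ cohomology ring of a finite group is determined by
the stable module category of the group, and also by that of its principal
$p$-block. Only the linear triangulated structure is used: equivalences need
not respect the tensor product or the trivial module. The same holds for
$p$-adic cohomology and stable categories of lattices. Stable equivalences of
Morita type, and hence derived equivalences, preserve even the mod $p$ cochain
algebra up to quasi-isomorphism. For principal blocks over any field of
characteristic $p$, it follows that they preserve the group $P/\foc(\CF)$ and
the group algebra of $P/\hyp(\CF)$, where $\CF$ is the fusion system on a Sylow
$p$-subgroup $P$.
\end{abstract}

\section{Introduction}

We fix a prime $p$, a field $k$ of characteristic $p$, and a complete discrete
valuation ring $\CO$ of characteristic zero whose maximal ideal $\pi\CO$
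contains $p$. The letter $R$ stands for either $k$ or $\CO$. Modules are
finitely generated, and free over $R$. If $G$ is a finite group and $B$ is a
direct factor of the algebra $RG$, then $\stmod(B)$ denotes the stable category
of $B$-modules. By a {\it stable equivalence} we mean an $R$-linear equivalence
of triangulated categories between two such categories. Morita equivalences,
derived equivalences and stable equivalences of Morita type all induce stable
equivalences \cite{Ri}.

Linckelmann asks in \cite{LiFoc} how much of the local structure of a block can
be recovered from its algebra structure. He proves that for a block over a
sufficiently large $p$-adic ring, with fusion system $\CF$ on a defect group
$P$, the rank of $P/\foc(\CF)$ is invariant under stable equivalences of Morita
type. This rank is the dimension of $H^1(\CF,k)$, so one is led to ask whether
the whole ring $H^*(\CF,k)$ is an invariant. For a principal block this ring is
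$H^*(G,k)$, and we show that the answer is yes.

For an $RG$-module $M$, the functor $M\otimes_R-$ induces a homomorphism of
graded $R$-algebras
$$\mu_M : \hat H^*(G,R)\to \hExt^*_{RG}(M,M)\ .$$
We write $\thick_G(M)$ for the thick subcategory of $\stmod(RG)$ generated by
$M$. See \S\ref{background} for further notation.

\begin{Theorem}\label{main}
Let $G$, $G'$ be finite groups of order divisible by $p$. Let $B$, $B'$ be
direct factors of $RG$, $RG'$ containing the respective principal blocks; for
instance, the principal blocks or the whole group algebras. Suppose that there
is a stable equivalence $F:\stmod(B')\to\stmod(B)$. Then there are isomorphisms
of graded $R$-algebras
$$H^*(G,R)\cong H^*(G',R)\qquad\text{and}\qquad
\hat H^*(G,R)\cong\hat H^*(G',R)\ .$$
More precisely, setting $M=F(R)$, the following hold.

\smallskip\noindent (i)
The $R$-rank of $M$ is prime to $p$, and $\mu_M$ is an isomorphism.

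\smallskip\noindent (ii)
The functor $F^{-1}\circ(M\otimes_R-)$ is a triangulated equivalence
$\thick_G(R)\cong\thick_{G'}(R)$ which sends the trivial module to the trivial
module.
\end{Theorem}

\begin{Remark}\label{earlier}
For $p$-groups and $R=k$, the theorem follows from Carlson's characterisation
of endotrivial modules \cite{Ca}, which shows that $M$ is endotrivial; see also
\cite{LiStable} and \cite{CaRo}. Matsui \cite{Ma} recovers the cohomology
variety of a $p$-group from its triangulated stable category. For general
groups, block cohomology is known to be preserved by splendid equivalences
\cite{LiVar}, and its variety by arbitrary stable equivalences of Morita type
\cite{LiHH}. We are not aware of an earlier proof that the cohomology ring, or
even its Poincar\'e series, is preserved by Morita equivalences between
principal blocks.

In general $M$ is not endotrivial. Let $k$ be algebraically closed, and let $p$
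be an odd divisor of $q-1$. The Brauer tree of the principal block of
$k\mathrm{SL}_2(q)$ has a symmetry exchanging the trivial module and the
Steinberg module. This yields a Morita self-equivalence of the principal block
of $k(\mathrm{SL}_2(q)\times C_p)$ for which $M$ has dimension $q$ and $C_p$
acts trivially on $M$.
\end{Remark}

\begin{Corollary}\label{numerical}
Keep the hypotheses of Theorem \ref{main}. If $R=k$, then $G$ and $G'$ have the
same number of conjugacy classes of maximal elementary abelian $p$-subgroups of
each rank. If $R=\CO$, then the $p$-parts of $H_n(G,\Z)$ and $H_n(G',\Z)$ are
isomorphic for all $n>0$. In particular, the $p$-parts of the Schur multipliers
are then isomorphic.
\end{Corollary}

When the equivalence is given by a bimodule, the isomorphism lifts to cochains.
Let $C^*(G,k)$ be the augmented differential graded algebra of normalised
cochains of $G$, and let $BG^\wedge_p$ be the $p$-completed classifying space.

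\begin{Theorem}\label{cochains}
In the situation of Theorem \ref{main}, suppose that $R=k$ and that $F$ is of
Morita type. Then $C^*(G,k)$ and $C^*(G',k)$ are quasi-isomorphic as augmented
differential graded algebras. In particular, the loop space homology algebras
$H_*(\Omega(BG^\wedge_p),k)$ and $H_*(\Omega(BG'^{\,\wedge}_p),k)$ are
isomorphic.
\end{Theorem}

The next result concerns the focal and hyperfocal subgroups.

\begin{Corollary}\label{focal}
In the situation of Theorem \ref{main}, suppose that $R=k$. Let $\CF$, $\CF'$
be the fusion systems of $G$, $G'$ on Sylow $p$-subgroups $P$, $P'$.

\smallskip\noindent (i)
We have $|\hyp(\CF)|=|\hyp(\CF')|$. In particular, $G$ is $p$-nilpotent if and
only if $G'$ is.

\smallskip\noindent (ii)
If $F$ is of Morita type, or if $G$ is not $p$-nilpotent, then
$$k[P/\hyp(\CF)]\cong k[P'/\hyp(\CF')]\qquad\text{and}\qquad
P/\foc(\CF)\cong P'/\foc(\CF')\ .$$
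\end{Corollary}

Whether $P/\foc(\CF)$ itself, rather than its rank, is preserved is a question
raised in \cite{LiFoc} for blocks over $\CO$. Statement (ii) answers it for
principal blocks, and needs the equivalence only over the residue field, where
the theorem of Weiss used in \cite{LiFoc} is not available. The first
isomorphism in (ii) cannot in general be improved to an isomorphism of groups,
since there are nonisomorphic $2$-groups with isomorphic group algebras over
$\mathbb{F}_2$ \cite{GMR}. Statement (i) may be compared with the theorem of
Zhang and Zhou \cite{ZZ} that any block Morita equivalent over $k$ to the group
algebra of a $p$-group is nilpotent.

The method extends in part to other blocks. Let $k$ be algebraically closed,
and let $B$ be a block of $kG$ with a nontrivial defect group $P$, source
idempotent $i$ and fusion system $\CF$. We call a $B$-module $M$ a {\it unit}
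if $\dim_k(iM)$ is prime to $p$ and the canonical map
$H^n(\CF,k)\to\Ext^n_B(M,M)$ is bijective for all $n>0$.

\begin{Theorem}\label{blocks}
Let $k$ be algebraically closed. Let $B$, $B'$ be stably equivalent blocks of
$kG$, $kG'$, with nontrivial defect groups and with fusion systems $\CF$,
$\CF'$.

\smallskip\noindent (i)
If $B'$ has a unit, then $H^*(\CF,k)$ is isomorphic to a graded subalgebra of
$H^*(\CF',k)$.

\smallskip\noindent (ii)
If both blocks have units, then $H^*(\CF,k)\cong H^*(\CF',k)$, and every stable
equivalence between them sends units to units.

\smallskip\noindent (iii)
Every block of positive defect which is stably equivalent to a principal block
with an isomorphic fusion system has a unit.
\end{Theorem}

Besides principal blocks, statement (iii) applies to nilpotent blocks and
blocks with cyclic defect groups (see \cite[Chapters 8 and 11]{LiBook}), and to
blocks of symmetric groups \cite{ChRo}.

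\begin{Remark}
These results fall short of the full question in \cite{LiFoc}. We do not prove
that block cohomology is invariant for blocks without units, and we do not
decide whether a block algebra over $\CO$ determines its defect groups or its
fusion system.
\end{Remark}

The proof of Theorem \ref{main} has two steps. First, the rank of $F(R)$ is
prime to $p$. Over $k$ this is read off from the stable Grothendieck group, and
over $\CO$ from Th\'evenaz' duality for stable endomorphism rings \cite{Th}.
Second, the trace splits $\mu_M$ for any module of rank prime to $p$, as in the
work of Auslander and Carlson \cite{AuCa} and of Benson and Carlson
\cite{BeCa}. Thus each of the two cohomology rings embeds in the other, and
since they have finite length in each degree, the embeddings are isomorphisms.

\section{Background material}\label{background}

\begin{paragr}\label{stable-para}
Let $G$ be a finite group. The category $\stmod(RG)$ is triangulated, with
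shift functor $[1]=\Omega^{-1}$, and has the Krull--Schmidt property. If $B$ is
a direct factor of $RG$, then $\stmod(B)$ is a direct factor of $\stmod(RG)$.
For $RG$-modules $U$, $V$ and $n\in\Z$ we have
$$\hExt^n_{RG}(U,V)=\sHom_{RG}(U,V[n])\cong\hat H^n(G,\Hom_R(U,V))\ .$$
This $R$-module has finite length, is annihilated by $|G|$, and equals
$\Ext^n_{RG}(U,V)$ if $n>0$. A homomorphism factors through a projective module
if and only if it is a relative trace $\Tr^G_1(h)$ of an $R$-linear map $h$. In
particular, $\sEnd_{RG}(R)=R/|G|R$. Under the displayed isomorphism, $\mu_M$ is
the map induced on Tate cohomology by the homomorphism $R\to\End_R(M)$ sending
$1$ to $\Id_M$.
\end{paragr}

\begin{paragr}\label{K-para}
For a direct factor $B$ of $kG$, let $K(B)$ be the Grothendieck group of the
triangulated category $\stmod(B)$. It is the cokernel of the Cartan map; that
is, the Grothendieck group of $B$-modules modulo the classes of projective
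modules. It is a direct summand of $K(kG)$, and it is preserved by stable
equivalences. The class of a module $M$ is written $[M]$.

Let $\bar k$ be an algebraic closure of $k$. The Cartan map of $\bar kG$ is
injective, and $K(\bar kG)$ is a finite $p$-group. Scalar extension identifies
the Grothendieck group of projective $kG$-modules with a direct summand of that
of projective $\bar kG$-modules. It follows that $K(kG)\to K(\bar kG)$ is
injective. Indeed, suppose that a virtual $kG$-module $x$ becomes virtually
projective over $\bar k$. Some positive multiple of $x$ is virtually projective
over $k$, and the direct summand property shows that $x$ is so as well. See
\cite[Chapters 14--16]{Se} for these facts.

If $k$ is algebraically closed and $B$ is a block with defect group $P$, then
by a theorem of Brauer the largest elementary divisor of the Cartan matrix of
$B$ is $|P|$, and it occurs exactly once (see \cite[Chapter 3]{Na}). For
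$P\neq 1$, the group $K(B)$ is therefore the direct sum of $\Z/|P|\Z$ and a
group of smaller exponent.
\end{paragr}

\begin{paragr}\label{block-para}
Let $k$ be algebraically closed, and let $B$ be a block of $kG$ with defect
group $P$, source idempotent $i$ and fusion system $\CF$. The module $iB$ is
free over $kP$, and $\dim_k(iBi)/|P|$ is prime to $p$; see
\cite[Chapter 6]{LiBook}. The {\it block cohomology} $H^*(\CF,k)$ is the
subalgebra of $\CF$-stable elements in $H^*(P,k)$. For a principal block it is
isomorphic to $H^*(G,k)$.

By \cite{LiTrans} there is a canonical algebra homomorphism
$H^*(\CF,k)\to HH^*(B)$. For every $B$-module $M$ it induces an algebra
homomorphism $H^*(\CF,k)\to\Ext^*_B(M,M)$. The composite of the latter with the
restriction map $\Ext^*_B(M,M)\to\Ext^*_{kP}(iM,iM)$ is the map induced by
$iM\otimes_k-$; see \cite{LiTrans}, \cite{LiVar}.

If $\CF$ is the fusion system of $G$ on a Sylow $p$-subgroup $P$, then Puig's
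hyperfocal subgroup theorem states that $\hyp(\CF)=P\cap O^p(G)$. Thus
$P/\hyp(\CF)\cong G/O^p(G)$, and $P/\foc(\CF)$ is the abelianisation of this
group. It is also the case that $G/O^p(G)$ is the fundamental group of
$BG^\wedge_p$. See \cite{AKO}.
\end{paragr}

\begin{paragr}\label{Ainf-para}
We use the following facts on $A_\infty$-algebras over $k$; see \cite{Ke}. The
operation $m_n$ has degree $2-n$, and the component $f_n$ of an
$A_\infty$-morphism has degree $1-n$. By Kadeishvili's theorem, the cohomology
of a differential graded algebra carries an $A_\infty$-structure with $m_1=0$
which is quasi-isomorphic to that algebra. Every $A_\infty$-quasi-isomorphism
has a homotopy inverse. Two differential graded algebras, not necessarily
unital, which are $A_\infty$-quasi-isomorphic are linked by a chain of
quasi-isomorphisms of differential graded algebras.
\end{paragr}

\section{On modules of rank prime to $p$}

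In this section $G$ is a finite group with a nontrivial Sylow $p$-subgroup $P$.
The first lemma is the well-known trace argument.

\begin{Lemma}\label{trace}
If $M$ is an $RG$-module of rank prime to $p$, then $\mu_M$ is injective.
\end{Lemma}

\begin{proof}
The $RG$-homomorphism $\rk_R(M)^{-1}\tr:\End_R(M)\to R$ is a left inverse of
the map $R\to\End_R(M)$. Now use \ref{stable-para}.
\end{proof}

The next three lemmas allow us to recognise, inside the stable category, that
the rank of a module is prime to $p$. Let $W$ be the ring obtained from the
$p$-adic integers by adjoining the roots of unity whose order divides the
$p'$-part of $|G|$. It is a discrete valuation ring with maximal ideal $pW$. We
identify $W/pW$ with a subfield of $\bar k$ and regard Brauer characters as
$W$-valued functions. The Brauer character of a module then reduces modulo $p$
to its trace function.

\begin{Lemma}\label{projective}
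Let $x$ be a virtual $kG$-module with Brauer character $f$. If
$f(s)\in|C_G(s)|\,W$ for every $p$-regular element $s$ of $G$, then the class
of $x$ in $K(kG)$ is zero.
\end{Lemma}

\begin{proof}
By \ref{K-para} we may assume that $k=\bar k$. Write $f=\sum_\psi a_\psi
\Phi_\psi$, where $\psi$ runs over the irreducible Brauer characters and
$\Phi_\psi$ is the character of the corresponding projective indecomposable
module. As $K(kG)$ is a finite $p$-group, each $a_\psi$ lies in $\Z[1/p]$. By
the orthogonality relations,
$$a_\psi=\sum_s\frac{f(s)\,\psi(s^{-1})}{|C_G(s)|}\ ,$$
where $s$ runs over representatives of the $p$-regular classes. Thus $a_\psi$
lies in $W\cap\Z[1/p]=\Z$.
\end{proof}

\begin{Lemma}\label{field}
Let $M$ be a $kG$-module.

\smallskip\noindent (i)
The order of $[M]$ in $K(kG)$ divides $|P|$, and the order of $[k]$ is $|P|$.

\smallskip\noindent (ii)
If $\sEnd_{kG}(M)\cong k$ and $[M]$ has order $|P|$, then $\dim_k(M)$ is prime
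to $p$.
\end{Lemma}

\begin{proof}
Let $\varphi$ be the Brauer character of $M$. Lemma \ref{projective} applies to
$|P|\varphi$, so $|P|[M]=0$. Taking dimensions defines a homomorphism
$K(kG)\to\Z/|P|\Z$ which sends $[k]$ to $1$. This proves (i).

For (ii), removing projective summands changes neither the hypotheses nor
$\dim_k(M)$ modulo $p$. We may therefore assume that $M$ is indecomposable.
Then $\End_{kG}(M)$ is local, and has $k$ as a quotient algebra. Hence every
$kG$-endomorphism of $M$ is the sum of a scalar and a nilpotent endomorphism.

Suppose that $p$ divides $\dim_k(M)$. Then every $kG$-endomorphism of $M$ has
trace zero. Let $s$ be a $p$-regular element, and apply this to the sum of the
conjugates of $s$. We obtain
$$|G:C_G(s)|\,\varphi(s)\in pW\ .$$
Multiplying by the element $|P|/(p|G|)$ of $p^{-1}W$ gives
$$\frac{|P|}{p}\,\varphi(s)\in|C_G(s)|\,W\ .$$
By Lemma \ref{projective}, the order of $[M]$ divides $|P|/p$. This is a
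contradiction.
\end{proof}

The counterpart for lattices is a special case of the duality in \cite{Th}. We
include a direct proof.

\begin{Lemma}\label{lattice}
Let $M$ be an $\CO G$-module such that $\sEnd_{\CO G}(M)\cong\CO/|G|\CO$ as
$\CO$-algebras. Then the rank of $M$ is prime to $p$.
\end{Lemma}

\begin{proof}
Suppose that $p$ divides $\rk_\CO(M)$. By hypothesis, every
$f\in\End_{\CO G}(M)$ has the form $\lambda\Id_M+\Tr^G_1(g)$ with
$\lambda\in\CO$ and $g\in\End_\CO(M)$. Hence
$$\tr(f)=\lambda\,\rk_\CO(M)+|G|\,\tr(g)\in\pi\CO\ .$$
Thus $\pi^{-1}\tr$ is an $\CO$-valued linear form on $\End_{\CO G}(M)$. This
module is an $\CO$-direct summand of $\End_\CO(M)$, and the trace form on
$\End_\CO(M)$ is unimodular. So there is $h\in\End_\CO(M)$ with
$\tr(hf)=\pi^{-1}\tr(f)$ for all $f\in\End_{\CO G}(M)$. For all such $f$ we get
$$\tr(\Tr^G_1(h)f)=|G|\,\tr(hf)=\tr(\pi^{-1}|G|\,f)\ .$$
Since $\CO$ has characteristic zero, the trace form on $\End_{\CO G}(M)$ has
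zero radical. It follows that $\pi^{-1}|G|\,\Id_M=\Tr^G_1(h)$. Therefore
$\pi^{-1}|G|$ annihilates $\sEnd_{\CO G}(M)$, contrary to the hypothesis.
\end{proof}

\begin{Proposition}\label{rank}
Under the hypotheses of Theorem \ref{main}, the Sylow $p$-subgroups of $G$ and
$G'$ have the same order, and the rank of $M=F(R)$ is prime to $p$.
\end{Proposition}

\begin{proof}
Let $P'$ be a Sylow $p$-subgroup of $G'$. Since $F$ is an $R$-linear
equivalence, we have $\sEnd_{RG}(M)\cong R/|P'|R$.

Suppose that $R=k$. Both $B$ and $B'$ contain the principal block, so by Lemma
\ref{field}~(i) the groups $K(B)$ and $K(B')$ have exponents $|P|$ and $|P'|$.
These groups are isomorphic via $F$. Hence $|P|=|P'|$, and $[M]$ has order
$|P|$. Now Lemma \ref{field}~(ii) applies.

Suppose that $R=\CO$. As $|P|$ annihilates $\sEnd_{\CO G}(M)$, we see that
$|P'|$ divides $|P|$. The same argument for $F^{-1}$ gives $|P|=|P'|$. Now
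Lemma \ref{lattice} applies.
\end{proof}

\section{Proof of Theorem \ref{main}}

The equivalence $F$ induces an isomorphism of graded $R$-algebras
$$F_*:\hat H^*(G',R)\to\hExt^*_{RG}(M,M)\ .$$
By Proposition \ref{rank} and Lemma \ref{trace}, the map
$$F_*^{-1}\circ\mu_M:\hat H^*(G,R)\to\hat H^*(G',R)$$
is an injective homomorphism of graded $R$-algebras. Thus the length of
$\hat H^n(G,R)$ is at most that of $\hat H^n(G',R)$, for every $n\in\Z$. The
hypotheses are symmetric in $G$ and $G'$, so the same reasoning for $F^{-1}$
gives the opposite inequality. The lengths are finite, and hence $\mu_M$ is
bijective in every degree. This proves (i) and the assertion on Tate
cohomology. The algebra $H^*(G,R)$ is obtained by adjoining $R$ in degree zero
to the positive part of $\hat H^*(G,R)$, and likewise for $G'$. Thus
$H^*(G,R)\cong H^*(G',R)$.

By (i), the exact functor $M\otimes_R-$ is bijective on morphisms between
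shifts of $R$. Applying the five lemma in each variable and passing to direct
summands shows that it is fully faithful on $\thick_G(R)$. Idempotents split in
$\thick_G(R)$, so the essential image is a thick subcategory. It contains $M$
and is contained in $\thick_G(M)$, hence equals $\thick_G(M)$. This category
lies in $\stmod(B)$, and $F^{-1}$ maps it equivalently onto $\thick_{G'}(R)$,
sending $M$ to $R$. This proves (ii). \qed

\begin{proof}[Proof of Corollary \ref{numerical}]
By Quillen's theorem \cite{Qu}, the minimal prime ideals of $H^*(G,k)$
correspond bijectively to the conjugacy classes of maximal elementary abelian
$p$-subgroups of $G$, and the Krull dimension of the quotient by such a prime
is the rank of the subgroup. This gives the first statement. For $n>0$ we have
$H^{n+1}(G,\CO)\cong\CO\otimes_\Z H_n(G,\Z)$. The $\CO$-module structure of
this group determines the $p$-part of $H_n(G,\Z)$, which gives the second.
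\end{proof}

\section{Cochain algebras and hyperfocal subgroups}

\begin{proof}[Proof of Theorem \ref{cochains}]
Let $X$ be a $B$-$B'$-bimodule inducing $F$, so that $M=X\otimes_{B'}k$. Let
$E=\Ext^*_{kG}(M,M)$. We give $E$ an $A_\infty$-structure with $m_1=0$ which is
quasi-isomorphic to the endomorphism algebra of a projective resolution of $M$.

The algebra $C=C^*(G,k)$ is quasi-isomorphic to the endomorphism algebra of a
projective resolution of the trivial $kG$-module, and similarly for
$C'=C^*(G',k)$. The functors $M\otimes_k-$ and $X\otimes_{B'}-$ are exact,
preserve projective modules, and send the respective trivial modules to $M$.
By \ref{Ainf-para} they give $A_\infty$-morphisms
$$f:C\to E\qquad\text{and}\qquad f':C'\to E\ .$$
In positive degrees these induce $\mu_M$ and $F_*$ on cohomology. By Theorem
\ref{main}, both are therefore bijective on cohomology in positive degrees.
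They need not be so in degree zero, because $E^0=\End_{kG}(M)$ may be larger
than $k$.

Consider instead the parts of positive degree. For $n\geq 2$, the operation
$m_n$ sends $(E^{>0})^{\otimes n}$ into degrees at least $n+(2-n)=2$. Hence
$E^{>0}$ is a nonunital $A_\infty$-subalgebra of $E$. For $n\geq 1$, the
component $f_n$ sends $(C^{>0})^{\otimes n}$ into degrees at least
$n+(1-n)=1$. Hence $f$ restricts to an $A_\infty$-morphism $C^{>0}\to E^{>0}$.
The differential $C^0\to C^1$ is zero, so the cohomology of $C^{>0}$ is
$H^{>0}(G,k)$, and this restriction is a quasi-isomorphism. In the same way,
$f'$ restricts to a quasi-isomorphism $C'^{\,>0}\to E^{>0}$. By
\ref{Ainf-para}, the nonunital differential graded algebras $C^{>0}$ and
$C'^{\,>0}$ are quasi-isomorphic. Adjoining a unit to each proves the first
statement.

The second statement follows from the Eilenberg--Moore isomorphism of graded
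algebras $H_*(\Omega(BG^\wedge_p),k)\cong\Ext^*_{C}(k,k)$. This holds because
$BG\to BG^\wedge_p$ is a mod $p$ cohomology isomorphism and the fundamental
group of $BG^\wedge_p$ is a finite $p$-group; see \cite{DGI}.
\end{proof}

For equivalences which are not given by bimodules, we recover $G/O^p(G)$ from
the trivial module by forming successive extensions.

\begin{Lemma}\label{tower}
Let $G$, $G'$ be finite groups of order divisible by $p$, and set
$Q=G/O^p(G)$ and $Q'=G'/O^p(G')$. Let $\Psi:\thick_G(k)\to\thick_{G'}(k)$ be a
$k$-linear triangulated equivalence with $\Psi(k)\cong k$. Then $|Q|=|Q'|$ and
$\Psi(kQ)\cong kQ'$.
\end{Lemma}

\begin{proof}
Let $J$ be the radical of $kQ$. For $n\geq 1$, regard $L_n=kQ/J^n$ as a
$kG$-module; it lies in $\thick_G(k)$. Define $J'$ and $L'_n$ similarly.

The group $O^p(G)$ acts trivially on any module all of whose composition
factors are trivial. Therefore
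$$\Ext^1_{kG}(L_n,k)=\Ext^1_{kQ}(L_n,k)\cong\Hom_k(J^n/J^{n+1},k)\ .$$
The last isomorphism is the connecting map of the exact sequence
$$0\to J^n/J^{n+1}\to L_{n+1}\to L_n\to 0\ .$$
Set $e_n=\dim_k(J^n/J^{n+1})$. In the stable category, this sequence gives a
triangle
$$k^{\oplus e_n}\to L_{n+1}\to L_n\to k[1]^{\oplus e_n}$$
in which the components of the last morphism form a basis of
$\sHom_{kG}(L_n,k[1])$. This property determines $e_n$, and the isomorphism
class of $L_{n+1}$ in the stable category, from $L_n$ and $k$.

We have $\Psi(L_1)\cong L'_1$. By induction, $\Psi(L_n)\cong L'_n$ and
$e_n=\dim_k(J'^n/J'^{n+1})$ for all $n\geq 1$. Taking $n$ large proves both
statements.
\end{proof}

\begin{proof}[Proof of Corollary \ref{focal}]
Let $Q$ and $Q'$ be as in Lemma \ref{tower}, and let $\Psi$ be the equivalence
in Theorem \ref{main}~(ii). We have $|P|=|P'|$ by Proposition \ref{rank}, and
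$|Q|=|Q'|$ by Lemma \ref{tower}. By \ref{block-para}, the hyperfocal subgroups
have the same order. Since $G$ is $p$-nilpotent if and only if $\hyp(\CF)=1$,
this proves (i).

If $F$ is of Morita type, then $kQ\cong kQ'$ by the degree zero part of the
isomorphism of loop space homology algebras in Theorem \ref{cochains}.

If $G$ is not $p$-nilpotent, then $p$ divides $|O^p(G)|$, and by (i) it also
divides $|O^p(G')|$. Hence $\Tr^G_1$ vanishes on $\End_k(kQ)$, and
$$\sEnd_{kG}(kQ)=\End_{kG}(kQ)\cong kQ\ .$$
The same holds for $G'$, so Lemma \ref{tower} gives $kQ\cong kQ'$ again.

In both cases, passing to the largest commutative quotients yields
$k[P/\foc(\CF)]\cong k[P'/\foc(\CF')]$. A finite abelian $p$-group is
determined by its group algebra over a field of characteristic $p$ \cite{De}.
This proves (ii).
\end{proof}

\section{Proof of Theorem \ref{blocks}}

In this section $k$ is algebraically closed. Let $B$ be a block of $kG$ with a
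nontrivial defect group $P$, source idempotent $i$ and fusion system $\CF$. We
need the following form of a standard fact on heights.

\begin{Lemma}\label{height}
Let $M$ be a $B$-module. Then $\dim_k(iM)$ is prime to $p$ if and only if $[M]$
has order $|P|$ in $K(B)$. In that case the canonical map
$H^n(\CF,k)\to\Ext^n_B(M,M)$ is injective for all $n>0$.
\end{Lemma}

\begin{proof}
By \ref{block-para}, the assignment $[M]\mapsto\dim_k(iM)$ defines a
homomorphism $d:K(B)\to\Z/|P|\Z$. It sends the class of $Bi\otimes_{kP}k$ to
$\dim_k(iBi)/|P|$, so it is surjective. By \ref{K-para}, the exponent of $K(B)$
is $|P|$, and hence $d$ splits. By \ref{K-para} again, the kernel of $d$ has
exponent less than $|P|$. Thus $[M]$ has order $|P|$ if and only if $d([M])$
generates $\Z/|P|\Z$.

The composite of the canonical map with restriction to $\Ext^n_{kP}(iM,iM)$ is
$\mu_{iM}$, restricted to stable elements. If $\dim_k(iM)$ is prime to $p$,
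this is injective by Lemma \ref{trace}.
\end{proof}

Let $F:\stmod(B')\to\stmod(B)$ be a stable equivalence, let $M'$ be a unit of
$B'$, and set $M=F(M')$. The groups $K(B)$ and $K(B')$ are isomorphic, so the
defect groups of $B$ and $B'$ have the same order. By Lemma \ref{height},
applied first to $M'$ and then to $M$, the class $[M]$ has order $|P|$ and
$\dim_k(iM)$ is prime to $p$. We obtain an injective multiplicative map
$$H^{>0}(\CF,k)\to\Ext^{>0}_B(M,M)\cong\Ext^{>0}_{B'}(M',M')\cong
H^{>0}(\CF',k)\ .$$
Adjoining $k$ in degree zero proves (i). Moreover, if $H^n(\CF,k)$ and
$H^n(\CF',k)$ have the same dimension for all $n$, then this map is bijective
and $M$ is a unit.

If $B$ also has a unit, then the dimensions agree by (i) and symmetry. This
proves (ii).

Finally, the trivial module of a principal block of positive defect is a unit.
Indeed, it has dimension $1$ after applying a source idempotent, and the
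canonical map is then an injection between spaces of equal finite dimension, by
Lemma \ref{height} and \ref{block-para}. Suppose that $B'$ is principal and
that $\CF\cong\CF'$. Then the dimensions of $H^n(\CF,k)$ and $H^n(\CF',k)$
agree, so $F(k)$ is a unit of $B$. This proves (iii). \qed

\end{document}
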